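\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\p}{\partial}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\II}{\mathrm{II}}

\begin{document}
\title[Open $3$-manifolds and positive scalar curvature]{The classification of open $3$-manifolds\\ of positive scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which $3$-manifolds carry a complete metric of positive scalar curvature. An orientable $3$-manifold does so if and only if it is a locally finite connected sum of spherical $3$-manifolds and copies of $\Sp^1\times\R^2$. Nothing is assumed about the geometry or the topology at infinity. We also treat non-orientable manifolds, and we classify the orientable manifolds with a complete metric whose scalar curvature is nonnegative outside a compact set. The only contractible one is $\R^3$.
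\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is Problem 27 in Yau's list \cite{Yau}.

\medskip
\noindent\textbf{Question:} \emph{Which $3$-manifolds admit a complete metric of positive scalar curvature?}
\medskip

For closed manifolds the answer comes from the work of Schoen--Yau \cite{SY79,SY82}, Gromov--Lawson \cite{GL80b,GL83} and Perelman \cite{P}. For open manifolds of \emph{uniformly} positive scalar curvature it is due to Bessi\`eres--Besson--Maillot \cite{BBM} under bounded geometry, and to Gromov \cite{Gr} and Wang \cite{W3} in general; see also \cite{CWY}. Some quadratic decay of the curvature is allowed in \cite{BGS,Chen}.

Without a lower bound, the known results concern special classes of manifolds. Wang proved that a complete contractible $3$-manifold of positive scalar curvature is $\R^3$ if it is an increasing union of solid tori \cite{W1}, or if its fundamental group at infinity is trivial \cite{W2}. Chodosh--Lai--Xu \cite{CLX} treated all contractible manifolds and all open handlebodies under bounded geometry, and Yan--Zhu \cite{YanZ} did so under hypotheses on the Ricci curvature and the Green function. You--Zhang \cite{YZ} then settled these two classes under the sole hypothesis of nonnegative scalar curvature. The general question was left open, and for increasing unions of solid tori it was left open even under bounded geometry \cite[\S1.2]{CLX}, \cite[Conjecture 23]{Cho}.

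Let $\mathcal S$ be a locally finite family of disjoint embedded spheres in a $3$-manifold $M$. Cut $M$ along $\mathcal S$ and fill each new boundary sphere with a ball. We call $M$ a \emph{locally finite connected sum} of the components of the resulting manifold $M_{\mathcal S}$. The spheres need not separate, and a non-compact summand may contain infinitely many of the balls. For instance, $\Sp^2\times\Sp^1$, $\Sp^2\times\R$ and $\R^3$ are such sums of copies of $\Sp^3$.

We answer the question as follows.

\begin{theorem}\label{A}
A connected orientable $3$-manifold admits a complete metric of positive scalar curvature if and only if it is a locally finite connected sum of spherical $3$-manifolds and copies of $\Sp^1\times\R^2$.
\end{theorem}

The non-orientable case is Theorem \ref{nonor}. The existence of a decomposition is part of the conclusion, since an open $3$-manifold need not be a connected sum of prime manifolds \cite{Ma}. By Kazdan's deformation theorem \cite{Ka}, allowing nonnegative scalar curvature adds only the flat manifolds to the list. Our method needs the curvature hypothesis only near infinity.

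\begin{theorem}\label{B}
For a connected orientable $3$-manifold $M$, the following are equivalent.
\begin{enumerate}
\item $M$ has a complete metric whose scalar curvature is nonnegative outside a compact set.
\item $M$ is a locally finite connected sum of interiors of compact manifolds with empty or toral boundary, and all but finitely many summands are spherical or diffeomorphic to $\Sp^1\times\R^2$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{C}
Let $M$ be a connected, open, orientable, irreducible $3$-manifold with a complete metric whose scalar curvature is nonnegative outside a compact set. Then $M$ is $\R^3$ or the interior of a compact manifold with toral boundary. In particular:
\begin{enumerate}
\item if $M$ is contractible, it is diffeomorphic to $\R^3$;
\item if $M$ is an open handlebody, its genus is at most one;
\item if $M$ is an increasing union of solid tori, it is $\R^3$ or $\Sp^1\times\R^2$.
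\end{enumerate}
If the scalar curvature is positive everywhere, then $M$ is $\R^3$ or $\Sp^1\times\R^2$.
\end{corollary}

Items (1) and (2) strengthen the theorems of \cite{W2} and \cite{YZ}, which we do not use. Lott \cite{Lo} proved (2) under an area growth condition. Item (3) settles the problem from \cite{CLX,Cho} quoted above, without bounded geometry.

\medskip
\emph{1.1 Mean convex domains.} Our first tool reduces the problem to compact manifolds. Every compact set lies in a compact domain whose boundary can be made mean convex by a conformal change which is trivial on the given set and keeps the scalar curvature positive (Theorem \ref{convex}). The domain is one of Gromov's $\mu$-bubbles \cite{Gr}. Potentials that blow up at finite distance are used in a related way in \cite{CL,LUY}. We use the minimizing property of the bubble rather than its stability. It yields a trace inequality, which in turn yields the conformal factor.

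\medskip
\emph{1.2 Spheres and tori.} Next we exhaust $M$ by domains bounded by spheres and tori (Theorem \ref{tori}). The idea of looking for such an exhaustion comes from \cite{CLX}. You--Zhang \cite{YZ} found one for manifolds of positive scalar curvature with one end and finite first Betti number. We apply the level set method of Stern \cite{St} and Bray--Stern \cite{BS} to the equation $\Delta u=w|\nabla u|^2$, where $w$ is a slowly varying cut-off function.

\medskip
\emph{1.3 The idea of the proof of Theorem \ref{A}.} It remains to show that, up to connected sums, the regions between successive tori are eventually products. As in \cite{W1,W2}, the geometry of one compact set will bound the topology of arbitrarily large regions, but the bounds are of a different kind. Doubling a mean convex domain and applying Perelman's volume estimate, as in \cite{AST}, bounds the number of hyperbolic pieces. For the Seifert pieces we pass to finite covers. Many such pieces give a cover with many harmonic $1$-forms. One of these forms is then very small where the curvature hypothesis fails, and this contradicts the level set inequality.

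\medskip
\emph{1.4 The plan of this paper.} Section 2 collects the results that we quote. Sections 3 and 4 prove Theorems \ref{convex} and \ref{tori}. Section 5 introduces extensions of a domain, and Section 6 bounds their complexity. The main theorems are proved in Section 7, and non-orientable manifolds are treated in Section 8. Appendices A and B prove two auxiliary lemmas, and Appendix C constructs the metrics.

\section{Background}

Manifolds are smooth, and they are orientable until Section 8. A \emph{domain} is a compact submanifold of codimension zero, not necessarily connected.

\subsection{Spheres, tori and simplicial volume}
For a compact $3$-manifold $Y$, let $\widehat Y$ be obtained by filling all boundary spheres with balls, and let $\p_TY$ be the union of the boundary tori. \emph{Incompressible} means $\pi_1$-injective. We use the following standard facts \cite{AFW}.

\begin{itemize}
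\item[(F1)] The interior of $Y$ contains a \emph{Kneser system}: finitely many disjoint spheres which cut $Y$ into pieces $Y'$ with $\widehat{Y'}$ irreducible.
\item[(F2)] A compact connected irreducible manifold with a compressible boundary torus is a solid torus. Gluing irreducible manifolds along incompressible tori gives an irreducible manifold. If a manifold is cut along spheres and tori which are incompressible in the adjacent pieces, then these surfaces and pieces are $\pi_1$-injective in the whole manifold.
\item[(F3)] The simplicial volume $\|Y\|$, taken relative to the boundary, is additive under cutting along spheres and incompressible tori \cite{Gr82,BBF}. Let $Y$ be irreducible with empty or incompressible toral boundary. By geometrization and \cite{So}, either $\|Y\|=0$ and $Y$ is a graph manifold, or $\|Y\|\ge c_0$, where $c_0>0$ is an absolute constant.
\item[(F4)] A Seifert manifold with non-empty incompressible boundary either has a hyperbolic base orbifold, or is $\T^2\times I$, or is the twisted $I$-bundle $\mathcal K$ over the Klein bottle.
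\end{itemize}

\subsection{Scalar curvature}
We write $\kappa$ for the scalar curvature and $\kappa_-=\max(-\kappa,0)$. On a boundary, $n$ is the outward normal, $\II=\nabla n$ and $H=\operatorname{tr}\II$. \emph{Mean convex} means $H>0$.

\begin{theorem}[Meeks--Yau {\cite[Theorem 7]{MY80}}]\label{MY}
Let $X$ be a compact mean convex $3$-manifold. Its interior contains finitely many disjoint embedded minimal spheres and projective planes which generate $\pi_2$ of each component as a $\pi_1$-module. The family can be chosen invariant under a given finite group of isometries.
\end{theorem}

The theorem is stated in \cite{MY80} for convex boundary. One reduces to that case by attaching a collar foliated by mean convex surfaces, which closed minimal surfaces cannot enter. If $Y$ is a component of $X$ cut along the family, then $\widehat Y$ is irreducible. Indeed, a collapsing map $X\to\widehat Y$ is onto on $\pi_2$ and kills the generators, so $\pi_2(\widehat Y)=0$, and the Poincar\'e conjecture applies.

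\begin{theorem}[Perelman \cite{P}; see \cite{KL,AST}]\label{Per}
Let $N$ be a closed connected Riemannian $3$-manifold.
\begin{enumerate}
\item If $\kappa>0$, then $N$ is a connected sum of spherical manifolds and copies of $\Sp^2\times\Sp^1$.
\item $\|N\|\le c_1\int_N\kappa_-^{3/2}$, where $c_1$ is an absolute constant.
\end{enumerate}
\end{theorem}

The usual form of (2) is that $\kappa\ge-6$ implies $\operatorname{Vol}(N)\ge v_3\|N\|$. If $\|N\|>0$, the Yamabe constant is therefore negative, and the conformal class contains a metric with $\kappa=-6$. By H\"older's inequality its volume $V$ satisfies $6V^{2/3}\le\|\kappa_-\|_{L^{3/2}}$, which gives (2).

\begin{theorem}\label{double}
Let $X$ be a compact mean convex $3$-manifold and $DX$ its double.
\begin{enumerate}
\item If $\kappa>0$ on $X$, then $DX$ has a metric with $\kappa>0$ \textup{\cite[Theorem 5.7]{GL80a}}.
\item In general, $DX$ has a metric with $\int_{DX}\kappa_-^{3/2}\le 2\int_X\kappa_-^{3/2}+1$.
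\end{enumerate}
\end{theorem}

Item (2) follows from \cite[Proposition 3.1]{Mi}, which smooths the doubled metric in an arbitrarily thin strip while keeping $\kappa$ uniformly bounded below.

\begin{lemma}\label{strict}
If a connected open $3$-manifold has a complete metric with $\kappa\ge0$ outside a compact set, then it has one with $\kappa>0$ outside a compact set.
\end{lemma}

\begin{proof}
Let $\kappa\ge0$ outside a non-empty domain $Z$, and let $q\ge0$ be smooth with compact support in $M\setminus Z$. Solve $-\Delta v=q$ with zero boundary values on an exhaustion of $M\setminus\Int Z$. The solutions vanish on $\p Z$, so the Poincar\'e inequality on a fixed domain bounds their energy. Hence they increase to a solution $v_q\ge0$. Choose $q_1,q_2,\dots$ whose positivity sets cover $M\setminus Z$. If $\epsilon_j>0$ decrease fast enough, then $v=1+\sum\epsilon_jv_{q_j}$ is smooth and $\Delta v<0$ on $M\setminus Z$. Extend $v$ to a smooth positive function on $M$. The metric $v^4g$ is complete, and its scalar curvature $v^{-5}(\kappa v-8\Delta v)$ is positive outside $Z$.
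\end{proof}

\section{Mean Convex Domains}

In Sections 3--6, $(M,g)$ is a connected, open, complete $3$-manifold with $\kappa>0$ outside a compact set $K_0$, which may be empty.

\begin{theorem}\label{convex}
For every compact set $K\supset K_0$ there are a domain $\Omega$ with $K\subset\Int\Omega$ and a mean convex metric $g'$ on $\Omega$ such that $g'=g$ on $K$ and $\kappa_{g'}>0$ on $\Omega\setminus K_0$.
\end{theorem}

\begin{proof}
Let $\rho:M\to[0,\infty)$ be smooth and proper, with $|\nabla\rho|\le1$. Choose an interval $[c,a]\subset\rho(M)$ of regular values with $K\subset\{\rho<c\}$. Fix a smooth function $q:M\to[0,1]$ with compact support in $\{\rho>a\}$ and with $q=1$ on $\{a+2\le\rho\le a+3\}$. Let $\delta>0$ be small.

\smallskip
\noindent\emph{\textbf{Step 1}: the domain.}
There are a regular value $b$ and a smooth nondecreasing function $P$ on $[0,b)$ which vanishes on $[0,a+2]$, tends to $+\infty$ at $b$, and satisfies
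\[P'\le\tfrac12P^2+\delta\mathbf 1_{[a+2,a+3]}.\]
Indeed, let $P$ become positive on $[a+2,a+3]$, and afterwards let it solve $P'=\lambda(t)P^2$ with $0\le\lambda\le\frac12$. Any sufficiently large blow-up time can be arranged. We also write $P$ for $P\circ\rho$, so that $|\nabla P|\le\frac12P^2+\delta q$.

Let $h_0\ge0$ be smooth on $(a,\infty)$, zero on $[a+1,\infty)$, and tending to $+\infty$ at $a$. Put $h=h_0\circ\rho-P$ and $\Omega_*=\{\rho\le a+1\}$. Consider
\[\mathcal A(\Omega)=|\p\Omega|-\int(\mathbf 1_\Omega-\mathbf 1_{\Omega_*})h\]
on the sets of finite perimeter which agree with $\Omega_*$ outside a compact subset of $\{a<\rho<b\}$. Since $h\to+\infty$ as $\rho\to a$ and $h\to-\infty$ as $\rho\to b$, there is a minimizer $\Omega$, and it is a smooth domain (see \cite[Proposition 2.1]{Zhu} or \cite{CL}). Its boundary has $H=h\ge-P$.

\smallskip
\noindent\emph{\textbf{Step 2}: a trace inequality.}
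Let $\varphi\ge0$ be smooth on $\Omega$ and zero on $\{\rho\le a+2\}$. Comparing $\Omega$ with $\Omega\cap\{\varphi\le t\}$ gives, for almost every $t>0$,
\[|\p\Omega\cap\{\varphi>t\}|+\int_{\Omega\cap\{\varphi>t\}}P\le|\Omega\cap\{\varphi=t\}|.\]
Integrating in $t$, we get $\int_{\p\Omega}\varphi+\int_\Omega P\varphi\le\int_\Omega|\nabla\varphi|$. Take $\varphi=Pv^2$ and use $2P|v||\nabla v|\le\frac12P^2v^2+2|\nabla v|^2$. This gives
\begin{equation}\label{trace}
\int_{\p\Omega}Pv^2\le\int_{\Omega\cap\{\rho\ge c\}}\big(2|\nabla v|^2+\delta qv^2\big).
\end{equation}
The inequality holds on each component of $\Omega$ separately. We discard the components which miss $\{\rho\le c\}$.

\smallskip
\noindent\emph{\textbf{Step 3}: the conformal factor.}
Put $Y=\Omega\cap\{\rho\ge c\}$. By \eqref{trace},
\[\mathcal Q(v):=\int_Y\big(4|\nabla v|^2+2\delta qv^2\big)-\int_{\p\Omega}Pv^2\ \ge\ 2\int_Y|\nabla v|^2.\]
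So $\mathcal Q$ has a minimizer $v\ge0$ among the functions in $H^1(Y)$ equal to $1$ on $\{\rho=c\}$. It is smooth and solves
\[2\Delta v=\delta qv\ \text{ in }Y,\qquad 4\p_nv=Pv\ \text{ on }\p\Omega.\]
The strong maximum principle and Hopf's lemma give $v>0$. Moreover $2\int_Y|\nabla v|^2\le\mathcal Q(1)\le2\delta\int_Mq$. The collar $\{c\le\rho\le a\}$ does not depend on $\delta$, and $v$ is harmonic there. Hence $v\to1$ smoothly on $\{c\le\rho\le c'\}$ as $\delta\to0$, where $c'=(a+c)/2$.

Fix a cut-off function $\zeta$ equal to $0$ near $\{\rho\le c\}$ and to $1$ on $\{\rho\ge c'\}$, and set $g'=(1+\zeta(v-1))^4g$. For small $\delta$, the scalar curvature of $g'$ is positive on $\{c\le\rho\le c'\}$. On $\{\rho\ge c'\}$ it equals $v^{-4}(\kappa-4\delta q)$, which is also positive for small $\delta$. The mean curvature of $\p\Omega$ is
\[v^{-3}(Hv+4\p_nv)=v^{-2}(H+P)\ge0.\]
A further small conformal change near $\p\Omega$ makes it positive.
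\end{proof}

For a domain $Z$ with $K_0\subset\Int Z$, put $E_Z=M\setminus\Int Z$. Fix a compact collar $U_Z$ of $\p Z$ in $E_Z$. Fix also a metric $g_Z$ on $E_Z$ which equals $g$ outside $U_Z$ and makes $\p Z$ mean convex as the boundary of $E_Z$. Let $A_Z=\int_{E_Z}\kappa_-^{3/2}<\infty$, computed for $g_Z$. Theorem \ref{convex} has the following consequence.

\begin{corollary}\label{ext}
For every compact $K\supset Z\cup U_Z$ there is a domain $\Omega$ with $K\subset\Int\Omega$ such that $X=\Omega\setminus\Int Z$ has a mean convex metric which equals $g_Z$ on $K\cap X$ and has $\kappa>0$ outside $U_Z$. In particular $\int_X\kappa_-^{3/2}=A_Z$.
\end{corollary}

\section{Level Sets}

\subsection{An integral inequality}
For $w=0$, the next lemma is contained in the work of Stern \cite{St} and Bray--Stern \cite{BS}, whose proof we follow.

\begin{lemma}\label{stern}
Let $X$ be a compact Riemannian $3$-manifold whose boundary components are divided into two sets $\p_D$ and $\p_N$, and let $w$ be smooth. Let $u$ be a smooth map to $\R$ or to $\R/\lambda\Z$ with $\Delta u=w|\nabla u|^2$. Assume that $\p_nu=0$ on $\p_N$, and that $u$ is locally constant with $\nabla u\ne0$ on $\p_D$. Put $s=|\nabla u|$ and $\Sigma_t=u^{-1}(t)$. Then
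\[\int_X\Big(\frac\kappa2+\frac23w^2s^2-|\nabla w|s\Big)s+\int_{\p_N}Hs\ \le\ 2\pi\int\chi(\Sigma_t)\,dt+\int_{\p_D}\p_ns.\]
\end{lemma}

\begin{proof}
Where $s>0$, let $\nu=\nabla u/s$. Let $A$, $H_\Sigma=\operatorname{div}\nu$ and $K_\Sigma$ be the second fundamental form, mean curvature and Gauss curvature of the level surface. The equation gives
\begin{equation}\label{normal}
\p_\nu s=s(ws-H_\Sigma).
\end{equation}
By Bochner's formula,
\[s\Delta s=|\nabla^2u|^2-|\nabla s|^2+\Ric(\nabla u,\nabla u)+\langle\nabla u,\nabla\Delta u\rangle.\]
In particular $\Delta s\ge-Cs$ on $\{s>0\}$. We have $|\nabla^2u|^2-|\nabla s|^2\ge s^2|A|^2$ and $|A|^2\ge\frac12H_\Sigma^2$. The Gauss equation reads $2\Ric(\nu,\nu)=\kappa-2K_\Sigma+H_\Sigma^2-|A|^2$. Together with \eqref{normal}, these give
\begin{equation}\label{point}
\begin{split}
\frac{\Delta s}{s}&\ge\frac\kappa2-K_\Sigma+\frac34H_\Sigma^2+2ws(ws-H_\Sigma)-|\nabla w|s\\
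&\ge\frac\kappa2-K_\Sigma+\frac23w^2s^2-|\nabla w|s.
\end{split}
\end{equation}

Let $s_\epsilon=(s^2+\epsilon)^{1/2}$. Then $\Delta s_\epsilon\ge(s/s_\epsilon)\Delta s$ on $\{s>0\}$, and $\Delta s_\epsilon\ge0$ on $\{s=0\}$. On $\p_N$, differentiating the boundary condition gives $\p_ns_\epsilon=-\II(\nabla u,\nabla u)/s_\epsilon$. The divergence theorem and Fatou's lemma show that $\Delta s$ is integrable on $\{s>0\}$ and that
\begin{equation}\label{fatou}
\int_{\{s>0\}}\Delta s\le\int_{\p_D}\p_ns-\int_{\p_N}s\,\II(\nu,\nu).
\end{equation}
A regular level meets $\p_N$ orthogonally, so its boundary has geodesic curvature $H-\II(\nu,\nu)$. Integrate \eqref{point} over each regular level and apply the Gauss--Bonnet theorem. Then integrate in $t$, using Sard's theorem, the coarea formula and \eqref{fatou}. The terms containing $\II(\nu,\nu)$ cancel, and the inequality follows.
\end{proof}

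\begin{lemma}\label{exist}
Let $X$ be a compact Riemannian $3$-manifold with $\p X=\p_-\sqcup\p_+\sqcup\p_N$, each part a union of components. Assume that each component of $X$ meets both $\p_-$ and $\p_+$. For every smooth $w$ and every $L>0$ there is a unique smooth solution of
\[\Delta u=w|\nabla u|^2,\qquad u|_{\p_-}=0,\qquad u|_{\p_+}=L,\qquad \p_nu|_{\p_N}=0.\]
It satisfies $0\le u\le L$, and $\nabla u\neq0$ on $\p_-\cup\p_+$.
\end{lemma}

The proof is in Appendix A.

\subsection{Exhaustion by spheres and tori}

\begin{theorem}\label{tori}
Every compact subset of $M$ lies in the interior of a domain bounded by spheres and tori.
\end{theorem}

\begin{proof}
Let $Z$ be a domain whose interior contains $K_0$ and the given set. Using the metric $g_Z$, choose $L$ with
\begin{equation}\label{L}
2\pi L>\tfrac16A_Z+\tfrac14|\p Z|.
\end{equation}
By completeness there is a compactly supported smooth function $w:E_Z\to[0,1]$ with $w=1$ on $U_Z$ and $|\nabla w|\le e^{-L}$. Apply Corollary \ref{ext} with $K\supset Z\cup\operatorname{supp}w$, and cut $X$ along the surfaces of Theorem \ref{MY}.

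Let $\p_-$ and $\p_+$ be the unions of the non-spherical components of $\p Z$ and of $\p\Omega$, respectively. All other boundary components of the cut manifold are spheres with $H\ge0$. Let $X_0$ be the union of the pieces which meet both $\p_-$ and $\p_+$. Let $X_1$ be the union of those which meet $\p_-$ but not $\p_+$. On $X_0$, let $u$ be given by Lemma \ref{exist}, with $\p_N$ the union of the boundary spheres.

\smallskip
\noindent\emph{\textbf{Step 1}: no component $\Sigma$ of a regular level $\Sigma_t$, $0<t<L$, has genus zero.}
Otherwise, close up $\Sigma$ by disjoint discs in the filling balls. The resulting sphere bounds a ball in $\widehat{X_0}$. So $\Sigma$ cuts off a part of $X_0$ which is disjoint from $\p_\pm$. By the maximum principle and Hopf's lemma, $u=t$ on this part. This is impossible at a regular level.

Consequently, each regular level is either a union of closed tori or has $\chi(\Sigma_t)\le-1$.

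\smallskip
\noindent\emph{\textbf{Step 2}: if $X_0\neq\emptyset$, some regular level is a union of closed tori.}
Suppose not, so that $\int\chi(\Sigma_t)\,dt\le-L$. By \eqref{normal}, $\p_ns=-sH\le0$ on $\p_+$, and $\p_ns=-s(s+H)\le-s^2$ on $\p_-$. Since $w=1$ wherever $\kappa<0$, we have $\frac12\kappa s+\frac23w^2s^3\ge-\frac16\kappa_-^{3/2}$. Lemma \ref{stern} now gives
\[2\pi L\le\frac16A_Z+e^{-L}\int_{X_0}s^2-\int_{\p_-\cap X_0}s^2.\]
Because $w\le1$ and $u\le L$,
\[\operatorname{div}\big((e^{L-u}-1)\nabla u\big)=-e^{L-u}s^2+(e^{L-u}-1)ws^2\le-s^2.\]
Integration gives $\int_{X_0}s^2\le e^L\int_{\p_-\cap X_0}s$. Since $s-s^2\le\frac14$, we obtain $2\pi L\le\frac16A_Z+\frac14|\p Z|$, contrary to \eqref{L}.

\smallskip
Let $t$ be given by Step 2. Remove from $Z\cup X_1\cup\{u\le t\}$ thin collars of the spheres created by the cutting. (The last set is omitted if $X_0=\emptyset$.) What remains is a domain containing $Z$ and bounded by spheres and tori.
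\end{proof}

\section{Extensions}

\begin{definition}
A domain $Z$ with $K_0\subset\Int Z$ is \emph{admissible} if it is bounded by spheres and by tori which are incompressible in $E_Z$.

A domain $Q\subset E_Z$ is \emph{essential} if it is bounded by spheres and by tori which are incompressible in $E_Z$, and $\widehat Q$ is irreducible.

Let $Z$ be admissible and $Q\subset E_Z$ essential. We call $Z\cup Q$ an \emph{extension} of $Z$ if $Q\cap Z=\p_TZ$ and every component of $Q$ meets $Z$. The extension is \emph{trivial} if every component of $\widehat Q$ is a copy of $\T^2\times I$ with exactly one boundary torus in $Z$. We call $Z$ \emph{maximal} if all its extensions are trivial.
\end{definition}

An extension is again admissible. By (F2), an extension of an extension of $Z$ is an extension of $Z$.

We shall use the following construction twice. Let $Z$ be admissible, and let $W$ be a domain bounded by spheres and tori with $Z\subset\Int W$. Choose a Kneser system in $W\setminus\Int Z$. Remove thin collars of its spheres and of the spheres in $\p Z$. Let $Q(Z,W)$ be the union of the remaining components which meet $\p_TZ$.

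No component of $\widehat{Q(Z,W)}$ is a solid torus, because $\p_TZ$ is incompressible in $E_Z$. So all tori of $\p Q(Z,W)$ are incompressible in $Q(Z,W)$. By (F2):

\smallskip
\noindent$(\ast)$ \emph{$Z'=Z\cup Q(Z,W)$ is an extension of $Z$, provided that the tori of $\p_TZ'\subset\p_TW$ are incompressible in $E_{Z'}$.}

\begin{lemma}\label{push}
Let $C\subset M$ be compact.
\begin{enumerate}
\item $C$ lies in the interior of an admissible domain.
\item Every admissible $Z$ has an extension $Z'$ with $\p_TZ'\cap C=\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Among the domains given by Theorem \ref{tori} for $C\cup K_0$, take one with the fewest boundary tori. If one of these tori were compressible in the exterior, the loop theorem would let us attach a $2$-handle and turn it into a sphere.

(2) Consider the domains $W$ bounded by spheres and tori with $Z\subset\Int W$ and $\p_TW\cap C=\emptyset$. They exist by Theorem \ref{tori}. Take one with the fewest boundary tori, and put $Z'=Z\cup Q(Z,W)$. Suppose that a torus of $\p Z'$ is compressible in $E_{Z'}$. Attaching a $2$-handle to $Z'$ and thickening along the spheres of $\p Z$ then gives a competitor with fewer tori. Hence $(\ast)$ applies.
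\end{proof}

\section{Finiteness}

In this section $Z$ is an admissible domain.

\subsection{Hyperbolic pieces}

\begin{proposition}\label{vol}
Every essential domain $Q\subset E_Z$ satisfies $\|\widehat Q\|\le c_1(2A_Z+1)$.
\end{proposition}

\begin{proof}
Take $X\supset Q$ from Corollary \ref{ext}. The tori of $\p Q$ are incompressible in $X$. Since $X$ is a retract of $DX$, they are incompressible in $DX$. By (F3), $\|\widehat Q\|=\|Q\|\le\|DX\|$. Now apply Theorems \ref{double}(2) and \ref{Per}(2).
\end{proof}

\subsection{Homology of finite covers}
For a compact $3$-manifold $Y$, let $H_1^\circ(Y)\subset H_1(Y;\R)$ consist of the classes whose intersection number with every embedded sphere and every properly embedded disc is zero.

\begin{lemma}\label{circ}
Let $V\subset Y$ be a domain bounded by spheres and by tori incompressible in $Y$. If $\pi_2(\widehat V)=0$, then $H_1(V;\R)$ maps into $H_1^\circ(Y)$.
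\end{lemma}

\begin{proof}
We may assume that $V\subset\Int Y$ and that the sphere or disc $S$ is transverse to $\p V$. Every circle of $S\cap\p V$ is null-homotopic in $Y$, hence in $\p V$. So each component of $S\cap V$ can be closed up inside $\p V$ to a singular sphere. This sphere is null-homologous in $\widehat V$, and therefore has intersection number zero with every loop in $\Int V$.
\end{proof}

\begin{proposition}\label{betti}
There is a constant $\beta_Z$ with the following property. Every compact subset of $E_Z$ lies in a domain $X\subset E_Z$ such that
\[\dim H_1^\circ(\widetilde X)\le\beta_Z\,d\]
for every covering $\widetilde X\to X$ of finite degree $d$, connected or not.
\end{proposition}

\begin{proof}
Apply Theorem \ref{convex} to a compact set containing $Z$, $U_Z$ and the given set. Give $X=\Omega\setminus\Int Z$ the metric $g'$. Then $\kappa>0$ on $X$, $H>0$ on $\p\Omega$, and $g'=g$ on $U_Z$. Let $\Gamma$ and $\widetilde U$ be the preimages of $\p Z$ and $U_Z$ in $\widetilde X$. The constants $C_i$ below depend only on $(U_Z,g)$.

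Let $\mathcal H$ be the space of closed and coclosed $1$-forms $\omega$ on $\widetilde X$ with $\omega(n)=0$. By Hodge theory and duality, $\omega\mapsto[\star\omega]$ identifies $\mathcal H$ with $H^2(\widetilde X,\p\widetilde X;\R)\cong H_1(\widetilde X;\R)$. The subspace $H_1^\circ(\widetilde X)$ corresponds to
\[\mathcal H^\circ=\Big\{\omega\in\mathcal H:\int_S\star\omega=0\text{ for all spheres and proper discs }S\Big\}.\]

\noindent\emph{\textbf{Step 1}: every $\omega\in\mathcal H^\circ$ satisfies}
\begin{equation}\label{L1}
\int_{\widetilde X}\kappa|\omega|\le C_1\int_\Gamma|\omega|.
\end{equation}
Choose $\omega_j\in\mathcal H$ with rational periods and $\epsilon_j:=\sup|\omega_j-\omega|\to0$. Write $\omega_j=du_j$, where $u_j:\widetilde X\to\R/\lambda_j\Z$. For a regular value $t$, let $k_j(t)$ be the number of components of $u_j^{-1}(t)$ which are spheres or discs. Let $S_j$ be the union of these components over all regular $t$. Each such component $\Sigma$, oriented by $\nabla u_j$, satisfies
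\[0<\int_\Sigma|\omega_j|=\int_\Sigma\star\omega_j=\int_\Sigma\star(\omega_j-\omega)\le\epsilon_j|\Sigma|.\]
The coarea formula gives $\int_{S_j}|\omega_j|^2\le\epsilon_j\int_{S_j}|\omega_j|$. By the Cauchy--Schwarz inequality, $\int_{S_j}|\omega_j|\le\epsilon_j\operatorname{Vol}(\widetilde X)$.

Since $\int_\Sigma\star\omega_j>0$, the integral class $[\Sigma]$ is non-zero in $H_2(\widetilde X,\p\widetilde X;\R)$. Pairing it with fixed forms representing an integral basis of $H^2(\widetilde X,\p\widetilde X;\R)$ shows that $|\Sigma|\ge a$, where $a>0$ does not depend on $j$. Hence
\[a\int k_j(t)\,dt\le\int_{S_j}|\omega_j|\longrightarrow0.\]
Now $\chi(u_j^{-1}(t))\le2k_j(t)$. Apply Lemma \ref{stern} to $u_j$ with $w=0$ and $\p_D=\emptyset$, and let $j\to\infty$. We get $\frac12\int_{\widetilde X}\kappa|\omega|+\int_{\p\widetilde X}H|\omega|\le0$. Since $H>0$ away from $\Gamma$, this proves \eqref{L1}.

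\smallskip
\noindent\emph{\textbf{Step 2}: a form in $\mathcal H^\circ$ is determined by its values at boundedly many points per sheet.}
Fix $r>0$ so small that the balls of radius $2r$ in $E_Z$ centred on $\p Z$ are half-balls contained in $U_Z$. They lift isometrically to $\widetilde X$. The elliptic estimates for the Neumann problem give
\[\sup_{B(x,r)}|\nabla\omega|\le C_2\int_{B(x,2r)}|\omega|\qquad(x\in\Gamma,\ \omega\in\mathcal H).\]
Let $F$ be a finite $\eta$-dense subset of $\p Z$, where $\eta<r$. Suppose that $\omega\in\mathcal H^\circ$ vanishes at all points above $F$. Then $|\omega|(x)\le C_2\eta\int_{B(x,2r)}|\omega|$ for every $x\in\Gamma$. Integrating over $\Gamma$ and using $\min_{U_Z}\kappa>0$, we find
\[\int_\Gamma|\omega|\le C_3\eta\int_{\widetilde U}\kappa|\omega|.\]
Fix $\eta$ with $C_1C_3\eta<1$. Then \eqref{L1} forces $\omega=0$. So evaluation at the $d\cdot\#F$ points above $F$ is injective on $\mathcal H^\circ$, and we may take $\beta_Z=3\cdot\#F$.
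\end{proof}

\subsection{Seifert pieces}

\begin{lemma}\label{cover}
Let a compact $3$-manifold $G$ be cut by disjoint tori into Seifert pieces with non-empty incompressible boundary. Let $V_1,\dots,V_m$ be distinct pieces with hyperbolic base. Then $G$ has a covering of some finite degree $d$ in which the interior of the preimage of $\bigcup V_i$ contains $r\ge md/294$ loops and $r$ tori whose intersection matrix is nonsingular.
\end{lemma}

We prove this in Appendix B. For an extension $Z\cup Q$ with $\|\widehat Q\|=0$, let $m(Q)$ be the supremum of the number of pieces with hyperbolic base, over all decompositions of $\widehat Q$ along incompressible tori into Seifert pieces.

\begin{proposition}\label{seif}
Suppose that $\|\widehat Q\|=0$ for every extension $Z\cup Q$ of $Z$. Then $m(Q)\le294\beta_Z$ for every such extension.
\end{proposition}

\begin{proof}
Fix a decomposition of $\widehat Q$ with pieces $V_1,\dots,V_m$ of hyperbolic base, whose tori avoid the filling balls. Choose $X\supset Q$ by Proposition \ref{betti}. By Lemma \ref{push}, $Z\cup Q$ has an extension $Z\cup Q\cup Q'$ whose boundary tori miss $X$. By hypothesis, our decomposition extends to one of $G=\widehat{Q\cup Q'}$ into Seifert pieces.

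Restrict the covering of Lemma \ref{cover} to $Q\cup Q'$. It is trivial over the boundary spheres. The frontier of $Q\cup Q'$ in $E_Z$ consists of these spheres and of tori which miss $X$. Gluing on trivial coverings along the spheres, we therefore obtain a covering $\widetilde X\to X$ of degree $d$.

After an isotopy, the loops and tori of Lemma \ref{cover} miss the filling balls and so lie in $\widetilde X$. The loops are linearly independent in $H_1(\widetilde X;\R)$, because the intersection matrix is nonsingular. They lie in $H_1^\circ(\widetilde X)$ by Lemma \ref{circ}, applied to the preimages of the domains $V_i\cap Q$. Thus $md/294\le\beta_Zd$.
\end{proof}

\begin{corollary}\label{max}
Every admissible domain has a maximal extension.
\end{corollary}

\begin{proof}
By Proposition \ref{vol}, $Z$ has an extension $Z_1=Z\cup Q_1$ for which $\|\widehat{Q_1}\|$ is within $c_0/2$ of the supremum over all extensions. By (F3), every extension $Z_1\cup Q$ has $\|\widehat Q\|=0$. By Proposition \ref{seif}, there is an extension $Z_2=Z_1\cup Q_2$ which maximizes $m(Q_2)$.

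Since $m$ is superadditive, every extension $Z_2\cup Q$ has $m(Q)=0$. The components of $\widehat Q$ have non-empty boundary, so by (F4) each is $\T^2\times I$ or $\mathcal K$. Such an extension is either trivial or has fewer boundary tori than $Z_2$. The same holds with $Z_2$ replaced by any of its extensions. Hence an extension of $Z_2$ with the fewest boundary tori is maximal.
\end{proof}

\section{Proof of the Main Theorems}

\begin{proposition}\label{decomp}
Let $(M,g)$ be as in Section 3. Then $M$ is a locally finite connected sum of interiors of compact irreducible manifolds with empty or toral boundary.
\end{proposition}

\begin{proof}
By Lemma \ref{push} and Corollary \ref{max}, $M$ is exhausted by maximal admissible domains $Z_0,Z_1,\dots$ with $Z_i\subset\Int Z_{i+1}$. Choose Kneser systems in $Z_0$ and in each $Z_{i+1}\setminus\Int Z_i$. Let $\mathcal S$ consist of these systems and of all spheres in the boundaries $\p Z_i$. It is locally finite. Put $Q_i=Q(Z_i,Z_{i+1})$ and $Z_i'=Z_i\cup Q_i$.

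\smallskip
\noindent\textbf{Claim:} \emph{$Z_i'$ is an extension of $Z_i$.}

By $(\ast)$, it suffices to consider a loop $\gamma$ on a torus $T\subset\p_TZ_i'\subset\p_TZ_{i+1}$ which bounds a singular disc $D$ in $E_{Z_i'}$. By Lemma \ref{push}, $Z_{i+1}$ has an extension $Z_{i+1}\cup Q'$ whose boundary tori miss $D$. This extension is trivial. So the component $Q'_T$ of $Q'$ adjacent to $T$ is $T\times I$ with some balls removed. Its frontier in $E_{Z_i'}$ consists of spheres and of a torus which misses $D$. Make $D$ transverse to these spheres. The piece of $D$ adjacent to $\gamma$ lies in $Q_T'$, and its other boundary circles lie on the spheres. Hence $\gamma$ is null-homotopic in $Q_T'$, and so in $T$. This proves the claim.

\smallskip
Since $Z_i$ is maximal, $Z_i'$ is a trivial extension. The tori $\p_TZ_i$ cut $M_{\mathcal S}$ into compact irreducible blocks. We have shown that every block which comes from $Z_{i+1}\setminus\Int Z_i$ and meets $\p_TZ_i$ is a product joining one torus of $\p Z_i$ to one torus of $\p Z_{i+1}$. So each component of $M_{\mathcal S}$ consists of one block $B$, with an infinite chain of products attached to each boundary torus of $B$. It is therefore diffeomorphic to $\Int B$.
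\end{proof}

For a summand $N\cong\Int B$, let $N^\circ$ be the corresponding component of $M\setminus\bigcup\mathcal S$. Let $B^\circ\subset N^\circ$ be the domain obtained from the block $B$ by removing slightly enlarged filling balls. Since $N^\circ$ is bounded by spheres, $\pi_1(B)=\pi_1(B^\circ)$ injects into $\pi_1(M)$. Call $N$ \emph{exceptional} if $B$ is neither spherical nor a solid torus. In that case $B$ is aspherical, and its boundary is empty or incompressible.

The metrics required by Theorems \ref{A} and \ref{B} are constructed in Appendix C. Here we prove that the topological conditions are necessary.

\begin{proof}[Proof of Theorem \ref{A}]
For closed $M$ this is Theorem \ref{Per}(1). For open $M$, apply Proposition \ref{decomp} with $K_0=\emptyset$. By Theorem \ref{convex}, each $B^\circ$ lies in a connected domain $\Omega$ with a mean convex metric of positive scalar curvature. The group $\pi_1(B)$ injects into $\pi_1(\Omega)$, hence into $\pi_1(D\Omega)$. The latter is virtually free by Theorems \ref{double}(1) and \ref{Per}(1). A virtually free group contains neither $\Z^2$ nor the fundamental group of a closed aspherical $3$-manifold. So no summand is exceptional.
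\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
We may assume that $M$ is open. By Lemma \ref{strict}, Proposition \ref{decomp} applies. We must show that only finitely many summands are exceptional. Only finitely many of the sets $N^\circ$ meet $Z_0$, and we disregard these. Any finite union of the domains $B^\circ$ of the other exceptional summands is essential in $E_{Z_0}$. By Proposition \ref{vol} and (F3), all but finitely many of these $B$ are graph manifolds.

Each such graph manifold $B$ has a covering of some degree $d$ with first Betti number at least $d/294$. There are three cases.
\begin{itemize}
\item $B$ is a closed Seifert manifold. If its base is hyperbolic, the base has Euler characteristic at most $-1/42$, and we pull back to an orientable surface covering it. If the base is Euclidean, we pull back to a torus covering it with degree at most $6$.
\item $B$ is not a closed Seifert manifold and has a piece with hyperbolic base. Then Lemma \ref{cover} applies.
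\item All pieces are $\T^2\times I$ or $\mathcal K$. Then $B$ is covered with degree at most $2$ by $\T^2\times I$ or by a torus bundle.
\end{itemize}
Take $m$ such summands $N_1,\dots,N_m$. Passing to disjoint copies, we may assume that their coverings have the same degree $d$. They define a covering $\widetilde M\to M$ which is trivial outside $\bigcup N_i^\circ$. Since the $N_i^\circ$ are bounded by spheres, the Mayer--Vietoris sequence shows that $\bigoplus_iH_1(\widetilde{B_i^\circ};\R)$ injects into $H_1(\widetilde M;\R)$. Choose $X\supset\bigcup B_i^\circ$ by Proposition \ref{betti}. By Lemma \ref{circ}, the direct sum injects into $H_1^\circ(\widetilde X)$. Hence $m\le294\beta_{Z_0}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Each sphere of $\mathcal S$ bounds a ball in $M$. As $M$ is open, any two of these balls are nested or disjoint. An infinite increasing chain of them exhausts $M$, by local finiteness, and then $M\cong\R^3$. If there is no such chain, the maximal balls are disjoint and locally finite, and the summand outside them is diffeomorphic to $M$. With Theorems \ref{A} and \ref{B}, this proves the first and last assertions.

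The manifolds in (1)--(3) are irreducible; in (1) this uses the Poincar\'e conjecture. A compact manifold with non-empty toral boundary has $b_1>0$ and $\chi=0$, which gives (1) and (2). In (3), $\pi_1(M)$ is locally cyclic. So the boundary tori are compressible, and (F2) applies.
\end{proof}

\section{Non-orientable Manifolds}

We regard the cone over $\R P^2$ as the orbifold $B^3/\{\pm1\}$.

\begin{theorem}\label{nonor}
A connected non-orientable $3$-manifold $M$ admits a complete metric of positive scalar curvature if and only if the following holds. There is a locally finite family of disjoint spheres and two-sided projective planes in $M$ such that cutting along it and coning off the new boundary components gives orbifolds of the form $\Sp^3/\Gamma$, with $\Gamma\subset O(4)$ finite, or $(\R\times\R^2)/\Gamma$, with $\Gamma\subset\operatorname{Isom}(\R)\times O(2)$ discrete and infinite.
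\end{theorem}

\begin{proof}
Sufficiency is proved in Appendix C. For necessity, let $\tau$ be the deck involution of the orientation cover $\widetilde M$. We run the proof of Theorem \ref{A} on $\widetilde M$ with $\tau$-invariant choices, as follows.
\begin{itemize}
\item The proof of Theorem \ref{convex} does not use orientability, so we apply it in $M$ and lift.
\item In Theorem \ref{tori} we take $Z$, $g_Z$, $w$ and the minimal surfaces invariant. Then $u$ is invariant by uniqueness, and so is the resulting domain.
\item Invariant Kneser systems come from Theorem \ref{MY}, applied to any invariant mean convex metric. We replace each projective plane by the boundary of its tubular neighbourhood.
\item In Lemma \ref{push} we minimize among invariant domains and use the loop theorem in $M$. Compressing a torus or Klein bottle there gives a sphere or two projective planes, which lift to spheres.
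\item In Proposition \ref{seif}, Corollary \ref{max} and Proposition \ref{decomp} we consider only invariant extensions. Propositions \ref{vol} and \ref{betti} need no change.
\end{itemize}
If $M$ is closed, one invariant Kneser system and Theorem \ref{Per}(1) suffice. In both cases we obtain an invariant family $\mathcal S$ whose summands are spherical or $\Sp^1\times\R^2$.

On an invariant sphere, $\tau$ is free and so reverses orientation. It also reverses the orientation of $\widetilde M$, so it preserves the two sides. Thus $\mathcal S$ projects to spheres and two-sided projective planes, and $\tau$ extends to $\widetilde M_{\mathcal S}$ with isolated fixed points.

It remains to identify $N/\tau$ for an invariant summand $N$. If $N$ is spherical, the action is conjugate to an isometric one by Dinkelbach--Leeb \cite{DL}. Otherwise $N$ is a solid torus $B$ with a chain of invariant products attached. By \cite[Theorem 8.1]{MS}, a finite group action on $\T^2\times I$ or $D^2\times I$ which preserves the union of the two ends is conjugate to a product action. Hence $N/\tau\cong\Int B/\tau$.

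By the equivariant loop theorem \cite{MY81}, $B$ has a meridian disc $D$ with $\tau D=D$ or $\tau D\cap D=\emptyset$. In the first case $\tau$ has an isolated fixed point on $D$ and exchanges its sides, so a parallel copy of $D$ falls under the second case. Then $D\cup\tau D$ cuts $B$ into two copies of $D^2\times I$. If $\tau$ exchanges them, $B/\tau$ is a solid Klein bottle. If it preserves them, $B/\tau$ consists of two cones over $\R P^2$ joined by a $1$-handle. This is the quotient of $\Sp^1\times D^2$ by $(\theta,x)\mapsto(-\theta,-x)$. In both cases $N/\tau$ has the stated form.
\end{proof}

\section*{Appendix A}

\begin{proof}[Proof of Lemma \ref{exist}]
A solution, and also the difference of two solutions, satisfies a linear equation $\Delta v=\langle b,\nabla v\rangle$ with $b$ bounded. The maximum principle and Hopf's lemma give uniqueness and the last assertions.

For existence we use the Leray--Schauder theorem in $C^{1,\alpha}(X)$. It suffices to bound the solutions of $\Delta u=\sigma w|\nabla u|^2$ with Dirichlet values $0$ and $\sigma L$, uniformly in $\sigma\in[0,1]$. They satisfy $0\le u\le L$. By the $W^{2,p}$ estimates, a gradient bound is enough.

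Suppose that $\Lambda_j=\max|\nabla u_j|=|\nabla u_j(x_j)|\to\infty$. The equation is unchanged when the metric is multiplied by $\Lambda_j^2$. In the rescaled metrics, based at $x_j$, a subsequence converges in $C^1_{\mathrm{loc}}$ to a bounded non-constant solution of $\Delta u=c|\nabla u|^2$, with $c$ constant. The limit is defined on $\R^3$, or on a half-space with a constant Dirichlet or a zero Neumann condition. Then $e^{-cu}$, or $u$ itself if $c=0$, is bounded and harmonic. By reflection and Liouville's theorem it is constant, a contradiction. Smoothness follows from elliptic regularity.
\end{proof}

\section*{Appendix B}

The construction below is a quantitative version of a standard one; compare \cite{He,LW}.

\begin{proof}[Proof of Lemma \ref{cover}]
We first cover each piece so that every boundary component over a torus $T$ corresponds to the subgroup $7\pi_1(T)$. This is clear for $\T^2\times I$. For $\mathcal K$ we first pass to its double cover $\T^2\times I$.

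Let $V$ be a piece whose base $O$ is hyperbolic and has $k\ge1$ boundary circles. Then $\chi(O)\le-k/6$. Indeed, $\chi(O)\le-1/6$ for $k=1$, $\chi(O)\le-1/2$ for $k=2$, and $\chi(O)\le2-k$ in general. Attach to each boundary circle a disc with one cone point of order $7$. The closed orbifold $\overline O$ so obtained has $\chi(\overline O)\le-1/42$. It is hyperbolic, so it is covered with some degree $e$ by a closed orientable surface $\overline F$. Let $F\subset\overline F$ be the preimage of $O$.

Pulling back gives a covering $V'\to V$ of degree $e$, with $V'\cong F\times\Sp^1$. On each boundary torus of $V$ choose a basis $(c,f)$, where $f$ is the fibre. The boundary tori of $V'$ correspond to the subgroups $\langle7c,f\rangle$. Let $c_1,\dots,c_l\subset\p V'$ be the curves representing $\pm7c$, one on each torus, oriented like $\p F$. The classes $c_1,\dots,c_l,f$ span a direct summand of $H_1(V';\Z)$, with a single relation $\sum c_i=jf$.

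Replacing $\overline F$ by a connected unbranched $7$-fold cover multiplies $j$ by $7$. So we may assume that $7$ divides $j$. Then there is a homomorphism $H_1(V';\Z)\to\Z/7$ with $f\mapsto1$ and $c_i\mapsto0$. The associated covering $\widetilde V$ is a circle bundle over $F$. It has degree $7e$ over $V$, and its boundary tori correspond to $\langle7c,7f\rangle$, as required.

If $\overline F$ has genus $\gamma$, then $2\gamma>-\chi(\overline F)\ge7e/294$. Choose $2\gamma$ simple closed curves in $\Int F$ forming a symplectic basis of $H_1(\overline F)$. The tori over these curves, and sections over the same curves, have a nonsingular intersection matrix in $\widetilde V$.

Finally, take disjoint copies of these coverings so that all pieces are covered with the same degree $d$. Over each side of a cutting torus $T$ there are then $d/49$ copies of the covering associated with $7\pi_1(T)$. So the coverings can be glued together. Each $V_i$ contributes at least $d/294$ loops and as many tori, and the contributions of different components are disjoint.
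\end{proof}

\section*{Appendix C: Construction of the metrics}

We prove sufficiency in Theorems \ref{A}, \ref{B} and \ref{nonor}.

\medskip
\noindent\textbf{C.1 The summands.} Give the spherical summands round metrics. Give $\R\times\R^2$ the product metric of a line and a paraboloid of revolution. It is complete, has $\kappa>0$, and descends to $\Sp^1\times\R^2$ and to the quotients in Theorem \ref{nonor}. On each of the finitely many other summands in Theorem \ref{B}, choose a metric equal to $dr^2+r\,g_{\mathrm{flat}}$ on the ends $[1,\infty)\times\T^2$. It is complete, and $\kappa=1/(2r^2)>0$ on the ends.

\medskip
\noindent\textbf{C.2 The necks.} In each summand the filling balls are disjoint and locally finite. We shrink them to geodesic balls $B(p_i,r_i)$ with $\sum r_i<1$.

Suppose that $\kappa>0$ at the two centres belonging to a sphere of $\mathcal S$. The construction of Gromov--Lawson \cite{GL80b} (see also \cite{SY79}) replaces the two balls, which may be taken arbitrarily small, by a neck with $\kappa>0$. The neck contains a round cylinder, which we take of length at least $1$. The construction is radial, so it also applies at the cone points $B^3/\{\pm1\}$. Every diffeomorphism of $\Sp^2$ or $\R P^2$ is isotopic to an isometry, so the gluings can be chosen to recover $M$. In Theorem \ref{B}, the condition $\kappa>0$ can fail at only finitely many centres, and there we insert arbitrary necks of length at least $1$.

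\medskip
\noindent\textbf{C.3 Completeness.} A path of finite length $\ell$ crosses only finitely many necks. So it eventually stays in one summand $N$ and the necks adjacent to it. For each ball, replace the part of the path between its first and last visits to the corresponding half of the neck by a segment in that ball. This shows that the points of the remaining path outside the necks stay within distance $\ell+2\sum r_i$ of a fixed point, for the original metric of $N$. This bounded set has compact closure and meets only finitely many balls. Hence the path stays in a compact subset of $M$, and the metric is complete.\qed

\end{document}
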